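\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\taumod}{\tau_{mod}}
\newcommand{\Flagt}{\operatorname{Flag}_{\tau_{mod}}}

\begin{document}

\title{Finite generation and geometric finiteness in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in $SL(d,\R)$, $d\not\equiv0,\pm1\pmod 8$, every finitely generated regular subgroup is virtually free or virtually a surface group, and that every finitely generated regular antipodal subgroup is relatively Anosov. No hyperbolicity, boundary map or non-distortion is assumed. Both theorems hold for all flag manifolds which have a Borsuk--Ulam property for the $2$-sphere. As an application, we determine the signatures in which all finitely generated groups acting properly on pseudo-Riemannian hyperbolic space are virtually free or virtually surface groups.
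\end{abstract}

\tableofcontents

\section{Introduction}

A finitely generated discrete group of isometries of the hyperbolic plane is virtually free or virtually a surface group. It is also geometrically finite: each of its limit points is conical or bounded parabolic. One dimension up, both statements fail. The first fails for fundamental groups of closed hyperbolic $3$-manifolds, and the second for the fiber subgroups of those which fiber over the circle.

In a semisimple Lie group $G$ of higher rank, a natural strengthening of discreteness is {\em regularity} with respect to a flag manifold $\Flagt$, also called divergence. For the manifold of full flags in $\R^d$ it requires that all ratios of consecutive singular values tend to infinity along the group. A regular subgroup is {\em antipodal}, or transverse, if its limit flags are pairwise in general position. It then acts on its limit set as a convergence group, as a Kleinian group does. Among the regular antipodal subgroups, the Anosov subgroups correspond to the convex cocompact Kleinian groups \cite{KLP}.

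Kapovich and Leeb \cite{KL} proposed several counterparts of geometric finiteness, and asked how they are related and which of them matter most. Three of their conditions (relatively RCA, relatively asymptotically embedded, relatively Finsler-straight) are equivalent, and define what are now called {\em relatively Anosov} subgroups. Zhu and Zimmer \cite{ZZ1} added further equivalent conditions, and Wang \cite{Wang} showed that the relative Morse condition is strictly stronger. Each of these conditions assumes some geometric or dynamical finiteness from the start, such as conicality, non-distortion or a boundary map.

We show that for a large class of flag manifolds no such assumption is needed: both theorems on Fuchsian groups remain true. The class is singled out by a topological property.

\begin{dfn}[Borsuk--Ulam property]\label{dfn:bu}
A flag manifold $\Flagt$ has the {\em Borsuk--Ulam property} if there is no continuous map $f:S^2\to\Flagt$ such that $f(s)$ and $f(-s)$ are antipodal for all $s\in S^2$.
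\end{dfn}

The circle at infinity of $\Hy^2$ has this property, and the sphere at infinity of $\Hy^3$ does not. By a {\em surface group} we mean the fundamental group of a closed orientable surface of genus $\geq1$. Our main results are:

\begin{thm}[Classification]\label{thm:A}
If $\Flagt$ has the Borsuk--Ulam property, then every finitely generated $\taumod$-regular subgroup of $G$ is virtually free or virtually a surface group.
\end{thm}

\begin{thm}[Geometric finiteness]\label{thm:B}
If $\Flagt$ has the Borsuk--Ulam property, then every infinite finitely generated $\taumod$-regular antipodal subgroup $\Ga<G$ is relatively $\taumod$-Anosov.

If $\Ga$ has at least three limit points, then its peripheral subgroups are virtually cyclic, and a finite index subgroup acts on the limit set as a finitely generated Fuchsian group acts on its own, up to topological conjugacy.
\end{thm}

The following flag manifolds have the Borsuk--Ulam property (Proposition~\ref{prop:list}):
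\begin{enumerate}
\item the full flags in $\R^d$, for $d\equiv2,3,4,5,6\pmod8$;
\item the $k$-planes in $\R^{2k}$, for $k$ odd;
\item the isotropic $k$-planes in a real symplectic vector space, for $k$ odd;
\item the orbit of the highest weight line in the $56$-dimensional representation of split $E_7$;
\item the isotropic $k$-planes in $\R^{k+1,k}$, for $k\equiv1,2\pmod4$, and either family of isotropic $k$-planes in $\R^{k,k}$, for $k\equiv2\pmod4$;
\item every self-opposite flag manifold of the same group which fibers over one of these.
\end{enumerate}
Evans and Riestenberg \cite{ER} found an antipodal $2$-sphere in every other self-opposite flag manifold of a split simple group. For these groups the list is therefore complete.

For the full flags we obtain:

\begin{cor}\label{cor:sl}
Let $d\not\equiv0,\pm1\pmod8$ and let $\Ga<SL(d,\R)$ be an infinite finitely generated discrete subgroup.

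(i) If $\Ga$ is regular and antipodal and contains no nontrivial unipotent element, then it is Borel Anosov.

(ii) If $\Ga$ is Zariski dense and is neither virtually free nor virtually a surface group, then its limit cone meets a wall of the Weyl chamber outside the origin. For $d=3$ the limit cone is the whole chamber.
\end{cor}

In particular, regular subgroups of $SL(3,\Z)$ are coherent, and none of them is the fundamental group of a hyperbolic $3$-manifold of finite volume.

The method also applies to proper actions on homogeneous spaces. Let $\Hy^{p,q}$ be the quadric $\{\langle v,v\rangle=-1\}$ in $\R^{p,q+1}$, a pseudo-Riemannian space form of signature $(p,q)$.

\begin{thm}[Space forms]\label{thm:C}
For $p\geq1$ and $q\geq0$ the following are equivalent:

(i) Every finitely generated subgroup of $O(p,q+1)$ which acts properly discontinuously on $\Hy^{p,q}$ is virtually free or virtually a surface group.

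(ii) $p\leq q$, or $p=q+1\not\equiv0\pmod4$, or $p=q+2\equiv2,3\pmod4$.
\end{thm}

For $p\leq q$ such groups are finite, by the Calabi--Markus phenomenon \cite{CM,Wolf}. For $p=q+1$ odd they are virtually cyclic \cite{Be1,Ka}. The case of $3$-dimensional anti-de Sitter space $\Hy^{2,1}$ goes back to Kulkarni and Raymond \cite{KR}. The first further case is $4$-dimensional anti-de Sitter space $\Hy^{3,1}$. Divisibility conditions of a similar kind are known for cocompact actions \cite{KMT} and for actions of connected groups \cite{KaT}.

\medskip
For {\em Anosov} subgroups of $SL(d,\R)$, the conclusion of Theorem~\ref{thm:A} is the subject of a question of Sambarino. It was proven by Canary and Tsouvalas \cite{CT} for $d=3,4$, by Tsouvalas \cite{Ts} for $d\equiv2\pmod 4$, and by Dey \cite{Dey} for the residues in item 1. The other items of the list were treated, again for Anosov subgroups, in \cite{DGR,PT,KiT,ER}. These proofs start from a word hyperbolic group and work with its boundary map. A regular subgroup is not assumed to be finitely presented, let alone hyperbolic, and its limit set need not be antipodal. For regular subgroups, the closest earlier result is that of Douba and Tsouvalas \cite{DT}. They determined the regular copies of $\Z^2$ in $SL(3,\R)$ and showed that no Zariski dense regular subgroup contains one. Such copies exist \cite[\S5.4]{KL}, so the torus cannot be left out of Theorem~\ref{thm:A}.

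Our proof of Theorem~\ref{thm:A} takes place in the Cayley graph. By regularity, any two far apart points of this graph determine a pair of antipodal flags. This allows us to say when a loop {\em surrounds} a point. The Borsuk--Ulam property forces one arc of each large theta graph to be surrounded by the other two, as in the plane. It follows that one-ended subgroups have finite index and that cyclic subgroups separate. Then the group virtually splits as a graph of free groups, and a theorem of Wilton \cite{Wi} finishes the proof.

The use of pairs of far apart points is modeled on the coarse van Kampen obstruction of Bestvina, Kapovich and Kleiner \cite{BKK}. Winding numbers in Cayley graphs were used by Bowditch \cite{Bo2} to recognize surface groups. The passage from a separating subgroup to a virtual splitting is due to Scott \cite{Sc}. In the proof of Theorem~\ref{thm:B} we use a form of Dey's Property (I) from \cite{Dey}.

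We do not prove a general converse. Both theorems fail for all flag manifolds of $Sp(2n,\R)$ which are not on the list (Example~\ref{ex:sp}), but our arguments say nothing about the full flags in $\R^d$ for $d\equiv0,\pm1\pmod8$.

\section{Preliminaries and notation}

\subsection{Regular subgroups}\label{sec:reg}

We follow the notation of \cite{KL,KLP}. Throughout, $G$ is a connected linear semisimple Lie group, $X$ is its symmetric space, $o\in X$ is a base point and $B(x,\rho)$ is an open ball in $X$. The distance $d_\Delta$ with values in the Weyl chamber $\Delta$ satisfies
\begin{equation}\label{eq:triangle}
\|d_\Delta(x,y)-d_\Delta(x',y')\|\leq d(x,x')+d(y,y').
\end{equation}

The face type $\taumod$ is always invariant under the opposition involution. It corresponds to a nonempty set of simple roots. The flags antipodal to a flag $\sigma\in\Flagt$ form an open cell $C(\sigma)$, which is contractible. The pairs of antipodal flags form an open subset $\Flagt^{opp}$ of $\Flagt\times\Flagt$. It is a fiber bundle over the first factor, with fibers $C(\sigma)$.

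A pair $(x,y)$ of points of $X$ is {\em $\taumod$-regular} if the roots belonging to $\taumod$ are positive on $d_\Delta(x,y)$. The ray from $x$ through $y$ then determines a flag $\tau(xy)\in\Flagt$. This flag depends continuously on the pair, and $\tau(xy)$ is antipodal to $\tau(yx)$.

A subgroup $\Ga<G$ is {\em $\taumod$-regular} if these roots, evaluated on $d_\Delta(o,\ga_no)$, tend to infinity for every sequence $(\ga_n)$ of distinct elements of $\Ga$. Its {\em limit set} $\La\subset\Flagt$ consists of the accumulation points of the flags $\tau(o\,\ga_no)$ for all such sequences. A subset of $\Flagt$ is {\em antipodal} if any two of its points are, and $\Ga$ is {\em antipodal} if $\La$ is.

\subsection{Convergence actions}\label{sec:conv}

We refer to \cite[\S2.3]{KL} for (discrete) convergence actions, parabolic elements, conical limit points and bounded parabolic points. We call a convergence action {\em geometrically finite} if every limit point is conical or bounded parabolic.

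A regular antipodal subgroup acts on $\La$ as a convergence group. If $|\La|\geq3$, then $\La$ is perfect and the action is minimal with finite kernel. The subgroup is {\em relatively $\taumod$-RCA} if this action is geometrically finite and the stabilizers of the bounded parabolic points are finitely generated. These stabilizers are the {\em peripheral subgroups}, and each has exactly one limit point. By \cite[Theorem 9.1]{KL}, relatively RCA is equivalent to relatively asymptotically embedded and to relatively Finsler-straight, and this is what we mean by {\em relatively $\taumod$-Anosov}. If all limit points are conical, the subgroup is $\taumod$-Anosov \cite{KLP}.

We need two theorems on convergence actions.

\begin{thm}[Tukia \cite{Tu}, Gabai \cite{Ga}, Casson--Jungreis \cite{CJ}]\label{thm:circle}
A faithful convergence action on the circle is topologically conjugate to the action of a discrete group of isometries of $\Hy^2$.
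\end{thm}

\begin{thm}[Bowditch {\cite[\S1]{Bo1}}]\label{thm:cantor}
A minimal convergence action of a finitely presented group on a Cantor set is geometrically finite. The group acts on a simplicial tree with finite quotient and finite edge stabilizers, so that the infinite vertex stabilizers are the stabilizers of the bounded parabolic points.
\end{thm}

\subsection{Some group theory}

Finitely generated subgroups of $G$ are residually finite (Malcev) and virtually torsion-free (Selberg). A discrete abelian subgroup of $G$ is finitely generated, because its Zariski closure is an abelian Lie group with finitely many components. By the theorems of Grushko and Stallings, a finitely generated torsion-free group is free or contains a finitely generated one-ended subgroup.

\begin{thm}\label{thm:graphs}
Let $\Ga$ be the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups.

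(i) {\em (Bestvina--Feighn \cite{BF})} If $\Ga$ contains no Baumslag--Solitar group, then it is word hyperbolic.

(ii) {\em (Wilton \cite{Wi})} If $\Ga$ is word hyperbolic and one-ended, then it is the fundamental group of a closed surface or contains a finitely generated one-ended subgroup of infinite index.
\end{thm}

Every Baumslag--Solitar group contains $\Z^2$ or $\Z[1/n]$ for some $n\geq2$. Hence (i) applies if all abelian subgroups of $\Ga$ are cyclic.

\section{Some topology of flag manifolds}

\subsection{Examples of the Borsuk--Ulam property}

Let $L$ be the nontrivial line bundle over $\R P^2$. Its Stiefel--Whitney class is $1+a$, where $H^*(\R P^2;\Z/2)=(\Z/2)[a]/(a^3)$.

\begin{lem}\label{lem:isotropic}
Let $p\geq k\geq1$. Suppose that $s\mapsto\xi(s)$, $s\in S^2$, is a continuous family of isotropic $k$-planes in $\R^{p,k}$ with $\xi(s)\cap\xi(-s)=0$ for all $s$. If $p=k$, then $k\equiv0\pmod4$. If $p=k+1$, then $k\equiv0,3\pmod4$.
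\end{lem}
\begin{proof}
The plane $\xi(s)$ is the graph of a linear isometric embedding $A(s):\R^k\to\R^p$. The map $A(s)-A(-s)$ is injective, and it is an odd function of $s$. It therefore embeds $L^{\oplus k}$ into the trivial bundle of rank $p$ over $\R P^2$. A complement has rank $p-k$ and Stiefel--Whitney class
$$(1+a)^{-k}=1+ka+\binom{k+1}{2}a^2 .$$
If $p-k\leq1$, the last coefficient is even, that is, $k\equiv0,3\pmod4$. If $p=k$, then $k$ is even as well.
\end{proof}

\begin{prop}\label{prop:list}
The flag manifolds in items 1--6 of the introduction have the Borsuk--Ulam property.
\end{prop}
\begin{proof}
Suppose that $f$ is a map as in Definition~\ref{dfn:bu}.

{\em Item 1.} Let $f_i(s)$ be the $i$-dimensional member of the flag $f(s)$. The lines
$$l_i(s)=f_i(s)\cap f_{d+1-i}(-s),\qquad 1\leq i\leq d,$$
span $\R^d$ and satisfy $l_i(-s)=l_{d+1-i}(s)$. Since $S^2$ is simply connected, we can choose unit vectors on them continuously. These are the columns of a map $g:S^2\to GL(d,\R)$ with $g(-s)=g(s)w$, where $w$ is a constant antidiagonal matrix with entries $\pm1$. Then $w^2=1$, and the $(-1)$-eigenspace of $w$ has dimension $j=\lfloor d/2\rfloor$ or $j=\lceil d/2\rceil$.

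The map $(s,v)\mapsto g(s)v$ trivializes the bundle $(S^2\times\R^d)/\bigl((s,v)\sim(-s,wv)\bigr)$. This bundle is the sum of $L^{\oplus j}$ and a trivial bundle. Thus $(1+a)^j=1$. This means that $4$ divides $j$, so $d\equiv0,\pm1\pmod8$.

{\em Items 2--4.} Here $\Flagt$ embeds into the projective space of a vector space $V$ with an alternating form $\omega$, so that antipodal flags go to lines which are not $\omega$-orthogonal. In items 2 and 3 we take for $V$ the $k$-th exterior power; the natural pairing on it is alternating because $k$ is odd. In item 4 we take the $56$-dimensional representation. Lift $f$ to $\tilde f:S^2\to V-\{0\}$. The function $\omega(\tilde f(s),\tilde f(-s))$ is odd and has no zero, which is impossible.

{\em Items 5 and 6.} Item 5 follows from Lemma~\ref{lem:isotropic}. Item 6 holds because the natural projections between flag manifolds preserve antipodality.
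\end{proof}

\subsection{Antipodal continua}

In this subsection $\Flagt$ has the Borsuk--Ulam property. The next lemma is a form of Property (I) from \cite{Dey}.

\begin{lem}\label{lem:tournament}
For $\sigma\in\Flagt$ there is a relation $<$ on $C(\sigma)$, open as a subset of $C(\sigma)^2$, such that for any two antipodal flags $x,y\in C(\sigma)$ exactly one of $x<y$ and $y<x$ holds.
\end{lem}
\begin{proof}
Let $A=C(\sigma)^2\cap\Flagt^{opp}$. Its components are open and path connected. We claim that the flip $(x,y)\mapsto(y,x)$ preserves none of them.

Otherwise there is a path $(x(t),y(t))$ in $A$ from some pair to its flip. The concatenation of the paths $x(t)$ and $y(t)$ is a loop $f:S^1\to C(\sigma)$ with $f(s)$ antipodal to $f(-s)$. The loop $s\mapsto(f(s),f(-s))$ in $\Flagt^{opp}$ projects to a null-homotopic loop in $\Flagt$, and the fibers of the projection are contractible. So it extends to a map $(f_1,f_2):D\to\Flagt^{opp}$ on the upper hemisphere $D\subset S^2$. Setting $f(s)=f_1(s)$ and $f(-s)=f_2(s)$ for $s\in D$, we contradict the Borsuk--Ulam property.

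Now choose one component from each pair of components exchanged by the flip, and let $<$ be their union.
\end{proof}

The relation need not be transitive. That it is transitive on connected sets is a classical observation, see Eilenberg \cite{Ei} and Michael \cite{Mi}.

\begin{lem}\label{lem:arc}
Let $\La\subset\Flagt$ be antipodal, and let $K\subsetneq\La$ be compact and connected with more than one point. Then $K$ is an arc, and $K$ minus its endpoints is open in $\La$.
\end{lem}
\begin{proof}
Choose $\sigma\in\La-K$. The relation from Lemma~\ref{lem:tournament} compares any two distinct points of $\La-\{\sigma\}$.

Suppose that $x<y<z<x$ in $K$. The set $S=\{w\in K: z<w\text{ and }w<y\}$ is open in $K$, and it contains $x$ but not $y$. Its frontier in $K$ is contained in $\{y,z\}$. Points $w$ near $y$ satisfy $w<z$, and points $w$ near $z$ satisfy $y<w$. So the frontier is empty, which contradicts connectedness.

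Hence $<$ is a linear order on $K$ with open rays. By compactness, the order topology is the topology of $K$. A nondegenerate compact connected metrizable ordered space is an arc. Let $a<b$ be its endpoints.

If $z\in\La-(K\cup\{\sigma\})$, then by connectedness either $z<w$ for all $w\in K$ or $w<z$ for all $w\in K$. Therefore $K-\{a,b\}$ equals the open set $\{z\in\La-\{\sigma\}:a<z\text{ and }z<b\}$.
\end{proof}

\begin{prop}\label{prop:limitset}
Let $\Ga<G$ be $\taumod$-regular and antipodal, with $|\La|\geq3$. Then $\La$ is a Cantor set or a circle.
\end{prop}
\begin{proof}
If the perfect compact set $\La$ is not a Cantor set, then it contains a continuum with more than one point, and hence also such a continuum different from $\La$. By Lemma~\ref{lem:arc}, some open subset of $\La$ is homeomorphic to $\R$. Its translates cover $\La$ by minimality, so $\La$ is a closed $1$-manifold. By the same lemma, a circle cannot be a proper subset of $\La$.
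\end{proof}

Note that finite generation has not been used so far.

\section{Coarse topology of regular subgroups}\label{sec:coarse}

This section contains the main argument. We work in a setting which covers both regular subgroups and proper actions on space forms.

\begin{dfn}
Let $Z\subset X\times X$ be invariant under $G$ and under the flip.

(i) $Z$ is {\em planar} if there is no continuous map $S^2\to Z$ which intertwines the antipodal map with the flip.

(ii) A subgroup $\Ga<G$ is {\em $Z$-regular} if for every $\rho>0$ we have $B(o,\rho)\times B(\ga o,\rho)\subset Z$ for all but finitely many $\ga\in\Ga$.
\end{dfn}

A planar set misses the diagonal, so in this case $Z$-regular subgroups are discrete.

\begin{thm}\label{thm:Z}
If $Z$ is planar, then every finitely generated $Z$-regular subgroup is virtually free or virtually a surface group.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:A}, given Theorem~\ref{thm:Z}]
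Let $Z$ be the set of $\taumod$-regular pairs. By \eqref{eq:triangle}, $\taumod$-regular subgroups are $Z$-regular. An equivariant map $S^2\to Z$, composed with $(x,y)\mapsto\tau(xy)$, would violate the Borsuk--Ulam property. So $Z$ is planar.
\end{proof}

For the rest of the section, $Z$ is planar and $\Ga$ is a finitely generated $Z$-regular subgroup. After passing to a subgroup of finite index, we assume that $\Ga$ is torsion-free.

\subsection{Loops surrounding a point}

Let $Y$ be the Cayley graph of $\Ga$ for a finite generating set, with its path metric, and let $j:Y\to X$ be a continuous equivariant map. By $Z$-regularity, for every $\rho>0$ there is $R(\rho)$ such that
\begin{equation}\label{eq:far}
d(x,y)\geq R(\rho)\quad\Longrightarrow\quad\{j(x)\}\times B(j(y),\rho)\subset Z
\end{equation}
for all $x,y\in Y$. We fix an integer $R\geq\max(1,R(1))$.

\begin{dfn}[Surrounding]
Let $c$ be a loop in $Y$ and $x$ a point with $d(x,c)\geq R$. We say that $c$ {\em surrounds} $x$ if the loop $t\mapsto(j(x),j(c(t)))$ is not null-homotopic in $Z$.
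\end{dfn}

This relation is $\Ga$-invariant. A product of based loops which do not surround $x$ does not surround $x$.

\begin{lem}[Escape]\label{lem:escape}
Suppose that some unbounded path starts at $x$ and stays at distance $\geq R$ from the loop $c$. Then $c$ does not surround $x$.
\end{lem}
\begin{proof}
Moving $x$ along the path changes the loop in $Z$ by a free homotopy. Choose $\rho$ so that $j\circ c$ lies in the ball $B=B(j(c(0)),\rho)$. The path reaches a point $x'$ with $d(x',c(0))\geq R(\rho)$. By \eqref{eq:far}, the contractible set $\{j(x')\}\times B$ lies in $Z$, and it contains the homotoped loop.
\end{proof}

\subsection{Theta graphs}

The next lemma is where planarity enters.

\begin{lem}[Theta lemma]\label{lem:theta}
Let $u,v,t_1,t_2,t_3\in Y$. Let $P_i$ be a path from $u$ to $t_i$ and $Q_i$ a path from $v$ to $t_i$, such that
$$d(P_i,Q_k)\geq R\quad\text{whenever } i\neq k .$$
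For $\{i,k,l\}=\{1,2,3\}$ with $i<k$, let $c_l$ be the loop $P_iQ_i^{-1}Q_kP_k^{-1}$. Then $c_l$ surrounds $t_l$ for at least one $l$.
\end{lem}
\begin{proof}
Since $t_l$ lies on both $P_l$ and $Q_l$, we have $d(t_l,c_l)\geq R$.

The six paths define a map $\phi$ from the complete bipartite graph $K=K_{2,3}$ to $Y$. We use the same letters for the vertices, edges and cycles of $K$ as for their images. Let $\Sigma_0\subset K\times K$ be the union of the twelve squares $P_i\times Q_k$ and $Q_k\times P_i$ with $i\neq k$. By hypothesis, $j\phi\times j\phi$ maps $\Sigma_0$ into $Z$, and it commutes with the flips.

The complex $\Sigma_0$ contains the six circles $\{t_l\}\times c_l$ and $c_l\times\{t_l\}$. Attach a disk along each of them and call the result $\Sigma$. The flip extends to $\Sigma$ by exchanging the disks in pairs.

We claim that $\Sigma$ is a $2$-sphere. It has $20$ vertices, $36$ edges and $18$ faces, and it is connected. Up to the flip and the symmetries of $K$, there are two kinds of edges, and each lies in exactly two faces:
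\begin{itemize}
\item $P_i\times\{v\}$ lies in the two squares $P_i\times Q_k$, $k\neq i$;
\item $P_i\times\{t_l\}$, $l\neq i$, lies in the square $P_i\times Q_l$ and in the disk on $c_l\times\{t_l\}$.
\end{itemize}
There are three kinds of vertices. The link of $(u,v)$ is a hexagon, the link of $(u,t_l)$ is a triangle, and the link of $(t_i,t_l)$ is a quadrilateral. Thus $\Sigma$ is a closed connected surface of Euler characteristic $2$, as claimed.

There is an equivariant map $S^2\to\Sigma$. Indeed, a path from a point of $\Sigma$ to its flip, followed by the flipped path, defines one on the equator. Extend it over one hemisphere by simple connectivity, and over the other by equivariance.

If no $c_l$ surrounds $t_l$, then the map $\Sigma_0\to Z$ extends over the three disks on the circles $\{t_l\}\times c_l$, and by equivariance over the other three. We obtain an equivariant map $S^2\to\Sigma\to Z$, contrary to planarity.
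\end{proof}

One-ended groups contain arbitrarily large theta graphs, and we deduce:

\begin{lem}\label{lem:loops}
Let $H\leq\Ga$ be a finitely generated one-ended subgroup. Suppose that the generating set of $\Ga$ contains one for $H$, so that the Cayley graph $Y_H$ of $H$ is a subgraph of $Y$. Then for every $r\geq R$ there is an edge loop $c$ in $Y_H$ with $d(1,c)\geq r$ which surrounds $1$.
\end{lem}
\begin{proof}
Choose an integer $n\geq1$ such that points at distance $\geq n$ in $Y_H$ have distance $\geq r$ in $Y$. In the following construction, distances are measured in $Y_H$.

Let $\ell:\R\to Y_H$ be a geodesic line with $\ell(0)=1$. Put $\ell^-=\ell((-\infty,-n])$ and $\ell^+=\ell([n,\infty))$. These rays are at distance $2n$. Since $H$ is one-ended, they are joined by an edge path outside any given ball. Follow such a path from $\ell^-$ up to the first vertex $t$ at distance $n$ from $\ell^+$, and call this initial part $a$. Let $b$ be a segment of length $n$ from $\ell^+$ to $t$. Then $d(a,\ell^+)\geq n$ and $d(b,\ell^-)\geq n$.

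Using successively larger balls, we find three such triples $(a_i,b_i,t_i)$ for which the sets $a_i\cup b_i$ have pairwise distance $\geq n$. Let $P_i$ run from $u=\ell(-n)$ along $\ell^-$ and then along $a_i$. Let $Q_i$ run from $v=\ell(n)$ along $\ell^+$ and then along $b_i$. For $i\neq k$ the paths $P_i$ and $Q_k$ have distance $\geq n$ in $Y_H$, and hence distance $\geq r$ in $Y$.

By Lemma~\ref{lem:theta}, some $c_l$ surrounds the vertex $t_l\in H$, and $d(t_l,c_l)\geq r$ in $Y$. Take $c=t_l^{-1}c_l$.
\end{proof}

\subsection{Subgroups of infinite index}

\begin{prop}\label{prop:index}
Every finitely generated one-ended subgroup $H\leq\Ga$ has finite index. Consequently, every finitely generated subgroup of infinite index is free.
\end{prop}
\begin{proof}
Choose the generating set as in Lemma~\ref{lem:loops}, and let $c$ be a loop in $Y_H$ with $d(1,c)\geq2R+1$ which surrounds $1$.

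If $H$ has infinite index, then the locally finite graph $H\backslash Y$ is infinite, so it contains a geodesic ray starting at the base vertex. This ray lifts to a ray $\eta$ in $Y$ with $\eta(0)=1$ and $d(\eta(t),H)=t$. For $t\leq R+1$ we have $d(\eta(t),c)\geq d(1,c)-t\geq R$. For $t\geq R+1$ we have $d(\eta(t),c)\geq t-1\geq R$, because $c\subset Y_H$. This contradicts Lemma~\ref{lem:escape}.

The second assertion follows by the theorems of Grushko and Stallings.
\end{proof}

\subsection{Cyclic subgroups}

Let $1\neq g\in\Ga$. The $\langle g\rangle$-translates of an edge path from $1$ to $g$ form a path $\ell:\R\to Y$ with $\ell(0)=1$. Let $N$ be the full subgraph of $Y$ on the vertices at distance $\leq R$ from $\ell$. It is connected, and $\langle g\rangle$ acts on it cocompactly. We call a component of $Y-N$ {\em deep} if it contains points arbitrarily far from $\ell$.

\begin{prop}\label{prop:separate}
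If $\Ga$ is one-ended, then $Y-N$ has at least two deep components.
\end{prop}
\begin{proof}
Suppose not. Let $U$ be the deep component if there is one, and $U=\emptyset$ otherwise. The components of $Y-N$ fall into finitely many $\langle g\rangle$-orbits. Hence $Y-U$ lies in the closed $r$-neighborhood of $\ell$ for some $r$.

Let $\ell^\pm$ be the two halves of $\ell$ which start at $1$. Since $g$ has infinite order, $d(\ell(s),\ell(t))\to\infty$ as $|s-t|\to\infty$. So the set $B$ of points within distance $r+R$ of both $\ell^+$ and $\ell^-$ is bounded. By Lemma~\ref{lem:loops} for $H=\Ga$, there is an edge loop $c$ which misses $B$ and surrounds $1$.

Call a path {\em one-sided} if it stays at distance $\geq R$ from $\ell^+$, or stays at distance $\geq R$ from $\ell^-$. By Lemma~\ref{lem:escape}, a one-sided loop does not surround $1$. The points of $U$ have distance $\geq R$ from both halves. A connected part of $c$ in $Y-U$ is covered by the closed $r$-neighborhoods of $\ell^+$ and $\ell^-$, and it misses $B$. It therefore lies in just one of these neighborhoods, and is one-sided.

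If $c$ lies in $U$ or misses $U$, it is thus one-sided, a contradiction. Otherwise, cut $c$ at one point of each of its maximal subarcs in $U$. This divides $c$ into finitely many one-sided arcs with endpoints in $U$. Join these endpoints to a common base point by paths in the connected set $U$. This writes $c$, up to conjugation and backtracking in $U$, as a product of one-sided loops. So $c$ does not surround $1$, again a contradiction.
\end{proof}

\subsection{From separation to surface groups}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Suppose that the torsion-free group $\Ga$ is not free. Then it contains a finitely generated one-ended subgroup. This subgroup has finite index by Proposition~\ref{prop:index}, so $\Ga$ is one-ended. By the same proposition, if $\Ga$ contains $\Z^2$ then it is virtually $\Z^2$, and we are done. Since discrete abelian subgroups are finitely generated, we may assume that all abelian subgroups of $\Ga$ are cyclic.

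Let $A=\langle g\rangle$ be a maximal abelian subgroup, so that $A$ is the centralizer of $g$. If $\ga\notin A$, then the commutator $[\ga,g]$ survives in a finite quotient of $\Ga$. The preimage of the centralizer of the image of $g$ is then a finite index subgroup which contains $A$ but not $\ga$.

Let $N$ be associated to $g$ as above. The elements $\ga$ with $\ga N\cap N\neq\emptyset$ form finitely many double cosets $A\ga A$. Hence there is a finite index subgroup $\Ga_1\geq A$ for which the translates $\ga N$, $\ga\in\Ga_1/A$, are pairwise disjoint.

Collapse each of these translates to a vertex. We obtain a connected graph $\bar Y$ on which $\Ga_1$ acts with cyclic or trivial vertex stabilizers. Let $v$ be the vertex coming from $N$. A deep component of $Y-N$ contains a point $\ga\in\Ga_1$, and therefore contains the connected set $\ga N$. By Proposition~\ref{prop:separate}, $v$ thus separates two other vertices of its orbit.

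Let $T$ be the block tree of $\bar Y$, that is, the incidence graph between the vertices of $\bar Y$ and its maximal connected subgraphs without a cut vertex. The group $\Ga_1$ acts on $T$ without inversions. Each edge stabilizer fixes a vertex of $\bar Y$, so it is cyclic or trivial. In $T$, the vertex $v$ lies strictly between two other points of its orbit. Three such points in a tree are never equidistant from a common point. Hence $\Ga_1$ has no fixed point in $T$, and therefore no finite orbit.

The action on the minimal invariant subtree expresses $\Ga_1$ as the fundamental group of a finite graph of groups with cyclic edge groups. The vertex groups are finitely generated, because $\Ga_1$ and the edge groups are. They have infinite index, so they are free by Proposition~\ref{prop:index}.

By Theorem~\ref{thm:graphs}(i), $\Ga_1$ is word hyperbolic. It is one-ended and has no finitely generated one-ended subgroup of infinite index. By Theorem~\ref{thm:graphs}(ii), it is the fundamental group of a closed surface.
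\end{proof}

\section{Geometric finiteness}

\subsection{Subgroups with one limit point}

The next lemma holds for every flag manifold. For peripheral subgroups of relatively Anosov groups compare \cite{ZZ1}.

\begin{lem}\label{lem:parabolic}
A $\taumod$-regular subgroup $\Pi<G$ with exactly one limit point is finitely generated and virtually nilpotent. If $G$ is simple, then all elements of $\Pi$ have zero translation number in $X$.
\end{lem}
\begin{proof}
Choose an irreducible representation $\psi:G\to SL(V)$ whose highest restricted weight space is a line with stabilizer of type $\taumod$, see \cite[\S4]{GW}. Let $\zeta:\Flagt\to\mathbb P(V)$ be the resulting embedding, and let $\sigma$ be the limit point of $\Pi$. By the Cartan decomposition, for every sequence of distinct elements $g_n\in\Pi$, each accumulation point of $\psi(g_n)/\|\psi(g_n)\|$ has rank one and image $\zeta(\sigma)$. In particular, $\psi|_\Pi$ has finite kernel and discrete image.

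Suppose that $\psi(g)$, $g\in\Pi$, has an eigenvalue of modulus $\neq1$. Then it has eigenvalues of modulus $>1$ and of modulus $<1$. The sequence $(g^n)$ shows that $\zeta(\sigma)$ lies in the sum of the generalized eigenspaces of the former, and the sequence $(g^{-n})$ shows the same for the latter. This is impossible.

So all eigenvalues have modulus one, which gives the last assertion. A discrete subgroup of $SL(V)$ with this property is finitely generated and virtually nilpotent, by \cite[\S5.3]{KL} and Auslander's theorem in the appendix of \cite{KL}. The same follows for its finite extension $\Pi$.
\end{proof}

\subsection{Finitely generated antipodal subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $|\La|=1$, the limit point is bounded parabolic and its stabilizer $\Ga$ is finitely generated. If $|\La|=2$, both limit points are conical. So let $|\La|\geq3$. By Proposition~\ref{prop:limitset}, there are two cases.

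If $\La$ is a circle, then by Theorem~\ref{thm:circle} the action, modulo its finite kernel, is conjugate to that of a finitely generated discrete group of isometries of $\Hy^2$. Such an action is geometrically finite.

If $\La$ is a Cantor set, we use that $\Ga$ is finitely presented by Theorem~\ref{thm:A}. The action is then geometrically finite by Theorem~\ref{thm:cantor}.

In both cases the peripheral subgroups are finitely generated and virtually nilpotent, by Lemma~\ref{lem:parabolic}. Thus $\Ga$ is relatively RCA. Being a non-elementary convergence group, $\Ga$ is not virtually abelian, so it is word hyperbolic by Theorem~\ref{thm:A}. Its virtually nilpotent subgroups are therefore virtually cyclic.

It remains to find the Fuchsian model when $\La$ is a Cantor set. Apply Theorem~\ref{thm:cantor} to a torsion-free finite index subgroup $\Ga_0$. We obtain $\Ga_0=\Pi_1*\dots*\Pi_s*F$, where $F$ is free and the infinite cyclic groups $\Pi_i$ represent the conjugacy classes of peripheral subgroups. Ping-pong on disjoint closed intervals, with $s$ parabolic generators and $\operatorname{rank}F$ hyperbolic ones, yields a Fuchsian group which is isomorphic to $\Ga_0$ with the same peripheral subgroups. The boundary of a relatively hyperbolic group is unique up to equivariant homeomorphism \cite[Theorem 9.4]{Bo3}. Hence the two actions on the limit sets are conjugate.
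\end{proof}

\section{Proper actions on space forms}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $k=q+1$. If $p<k$, all properly discontinuous groups are finite \cite{CM,Wolf}. The case $p=k=1$ is trivial. So let $p\geq k$ and $p\geq2$. We may pass to subgroups of $G=SO_0(p,k)$. By the criterion of Benoist \cite{Be1} and Kobayashi \cite{Ko}, a subgroup $\Ga<G$ acts properly discontinuously on $\Hy^{p,q}$ if and only if
\begin{equation}\label{eq:proper}
\text{the $k$-th largest singular value of $\ga$ tends to infinity along $\Ga$.}
\end{equation}

(ii)$\Rightarrow$(i). For $x,y\in X$ let $g_{xy}\in G$ be the transvection along the segment $xy$ which takes $x$ to $y$. It is diagonalizable with positive eigenvalues, and at most $k$ of them are $>1$. Let $Z$ be the set of pairs for which exactly $k$ are. By \eqref{eq:triangle} and \eqref{eq:proper}, properly discontinuous subgroups are $Z$-regular.

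For $(x,y)\in Z$, the eigenvectors of $g_{xy}$ with eigenvalues $>1$ span an isotropic $k$-plane $\xi(xy)$, which depends continuously on the pair. Since $g_{yx}=g_{xy}^{-1}$, we have $\xi(xy)\cap\xi(yx)=0$. Under condition (ii), Lemma~\ref{lem:isotropic} shows that $Z$ is planar, and Theorem~\ref{thm:Z} applies.

(i)$\Rightarrow$(ii). If (ii) fails, we construct a representation of $\pi_1(S)*\Z$ satisfying \eqref{eq:proper}, where $S$ is a closed surface of genus $\geq2$. This group is neither virtually free nor virtually a surface group.

We begin with the three signatures in the table below. For these, \eqref{eq:proper} is regularity with respect to the flag manifold of isotropic $k$-planes. We describe such planes as graphs of isometric embeddings $A:\R^k\to\R^p$. Two of them are antipodal if $A-A'$ is injective, because the symmetric part of $1-A^TA'$ is $\frac12(A-A')^T(A-A')$.

Let $SU(1,1)$ act on $\R^{2,1}$ and $\C^{1,1}$ in the usual way, and trivially on the definite summands. A cocompact surface subgroup of $SU(1,1)$ becomes an Anosov subgroup of $G$. The table gives its limit circle, parametrized by $\theta$, and one more isotropic $k$-plane. Here $t\in\R$ and $u\in\C$.
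$$
\begin{array}{c|c|c|c}
(p,k)&\R^{p,k}&\text{limit circle}&\text{extra plane}\\ \hline
(3,1)&\R^{2,1}\oplus\R&t\mapsto(e^{i\theta}t,0)&t\mapsto(0,t)\\
(4,2)&\C^{1,1}\oplus\C&u\mapsto(e^{i\theta}u,0)&u\mapsto(0,u)\\
(4,3)&\R^{2,1}\oplus\C^{1,1}&(t,u)\mapsto(e^{i\theta}t,e^{i\theta}u)&(t,u)\mapsto(\bar u,-t)
\end{array}
$$
The extra plane is antipodal to the whole circle. This is clear in the first two rows. In the last row, the equations $e^{i\theta}t=\bar u$ and $e^{i\theta}u=-t$ give $t=-t$, so $t=u=0$.

Antipodality is an open condition. Hence there is a cyclic Anosov subgroup whose two limit points are antipodal to the circle. By the combination theorem of Dey, Kapovich and Leeb \cite{DKL}, two residually finite Anosov subgroups with mutually antipodal limit sets have finite index subgroups which generate an Anosov free product. This gives the required representation in the three signatures.

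Next, $SL(2,\C)$ preserves the quadratic form $\operatorname{Re}\det(v,w)$ of signature $(4,4)$ on $\C^2\oplus\C^2$. The four largest singular values of each element coincide. Since $\pi_1(S)*\Z$ embeds discretely into $SL(2,\C)$ for every $S$, it has a representation satisfying \eqref{eq:proper} in signature $(4,4)$.

Condition \eqref{eq:proper} is preserved under orthogonal direct sums and under adding a trivial positive definite summand. If (ii) fails, then
$$p=k\equiv0\ (\mathrm{mod}\ 4),\qquad\text{or}\qquad p=k+1\text{ and }k\equiv0,3\ (\mathrm{mod}\ 4),\qquad\text{or}\qquad p\geq k+2 .$$
In each case $\R^{p,k}$ is the sum of copies of $\R^{4,4}$, at most one space from the table, and a positive definite space.
\end{proof}

\section{Comparing conditions for subgroups}

We can now place finite generation among the conditions of Kapovich and Leeb.

\begin{thm}\label{thm:compare}
Suppose that $\Flagt$ has the Borsuk--Ulam property. For an infinite $\taumod$-regular antipodal subgroup $\Ga<G$ the following properties are equivalent:

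(i) finitely generated

(ii) relatively RCA

(iii) relatively asymptotically embedded

(iv) relatively Finsler-straight

\noindent
Moreover, $\Ga$ is $\taumod$-Anosov if and only if it is finitely generated and has no parabolic element.
\end{thm}
\begin{proof}
The implication (i)$\Rightarrow$(ii) is Theorem~\ref{thm:B}. Properties (ii)--(iv) are equivalent by \cite[Theorem 9.1]{KL}, and (iii) implies (i) by \cite[\S3.3]{KL}.

Anosov subgroups are finitely generated and have no parabolic elements. Conversely, a peripheral subgroup contains an element of infinite order by Lemma~\ref{lem:parabolic}, and this element is parabolic. So if $\Ga$ is finitely generated and has no parabolic element, then all its limit points are conical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sl}]
(i) A parabolic element $g$ generates a subgroup with one limit point. It fixes a full flag, so its eigenvalues are real. They have modulus one by Lemma~\ref{lem:parabolic}. Hence $g^2$ is a nontrivial unipotent element. So $\Ga$ has no parabolic element, and Theorem~\ref{thm:compare} applies.

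(ii) By Theorem~\ref{thm:A}, $\Ga$ is not regular. Since it is discrete, there is a sequence $(\ga_n)$ for which $d_\Delta(o,\ga_no)$ diverges at bounded distance from a wall. By Benoist \cite{Be2}, the limit cone of a Zariski dense subgroup is the asymptotic cone of the set of vectors $d_\Delta(o,\ga o)$, and it is convex and invariant under the opposition involution. So it contains a ray in a wall. For $d=3$ the involution exchanges the two walls, and convexity gives the whole chamber.
\end{proof}

Finally, the hypothesis on the flag manifold is sharp for the symplectic groups. The embedding below is the source of the antipodal spheres noted in \cite{DGR,ER}.

\begin{example}\label{ex:sp}
Let $G=Sp(2n,\R)$ and let $\Flagt$ consist of isotropic flags all of whose members have even dimension. Put $m=\lfloor n/2\rfloor$. The irreducible representation of $SL(2,\C)$ on $\C^{2m}$ preserves a complex symplectic form. Taking its real part, we embed $SL(2,\C)$ into $Sp(4m,\R)\leq G$. The singular values occur in equal pairs, with gaps at all even places up to $n$. Hence discrete subgroups of $SL(2,\C)$ become $\taumod$-regular and antipodal, and their limit sets are equivariantly homeomorphic to the classical ones \cite[\S4.4]{KL}.

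Take a closed hyperbolic $3$-manifold which fibers over the circle. Its fundamental group violates the conclusion of Theorem~\ref{thm:A}, and the fiber subgroup violates the conclusion of Theorem~\ref{thm:B}.
\end{example}

\end{document}
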